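\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}

\newenvironment{proof}{{\bf Proof.}}{\hfill $\Box$\medskip}

\newcommand{\R}{{\mathbb R}}

\begin{document}

\begin{center}
{\bf \Large Null-Cobordisms, Products of Trees and Repeated Blocks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 1.5cm
\begin{abstract}
Gromov conjectured that a null-cobordant manifold of bounded geometry and volume $V$ is the boundary of a manifold of bounded geometry and volume $O(V)$. In this paper the bound $O(V(\log V)^n/\log\log V)$ is proved for unoriented cobordism in every dimension $n\geq 2$. It follows from a similar bound for filling cycles in complexes of bounded degree. A cycle is drawn in a product of binary trees and cut into blocks so small that almost all of them are repeated. Isomorphic blocks are then joined to each other instead of being filled. The conjecture itself remains open.
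\end{abstract}

\section*{Introduction}

R. Thom \cite{thom} proved that a closed smooth manifold $M$ is a boundary if and only if its Stiefel--Whitney numbers vanish. His proof gives no estimate for the size of a manifold $W$ bounded by $M$. M. Gromov \cite{gromov} proposed to measure this size by the volume of a metric of bounded geometry, and conjectured that the volume of $W$ can be taken linear in the volume $V$ of $M$.

Some of the known results are specific to low dimensions. F. Costantino and D. Thurston \cite{ct} obtained a quadratic bound for $3$-manifolds. R. Kowalick, J.-F. Lafont and B. Minemyer \cite{klm} filled a surface having $V$ triangles with $O(V(\log V)^2)$ tetrahedra.

In arbitrary dimension, G. Chambers, D. Dotterrer, F. Manin and S. Weinberger \cite{cdmw} made Thom's proof quantitative and obtained a polynomial bound. Using the thick embeddings of Gromov and Guth \cite{gg}, Manin and Weinberger \cite{mw} improved it to $O(V^{1+\varepsilon})$ for every $\varepsilon>0$. These proofs begin by embedding $M$ in a Euclidean ball, and the volume of $W$ is controlled by that of the ball.

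\bigskip

In this paper we replace the ball by a complex built from $M$, and we obtain a null-cobordism of volume
$$O\left(\frac{V(\log V)^n}{\log\log V}\right),\qquad n=\dim M\geq 2.$$
This falls short of the conjecture in two respects: the bound is not linear, and $W$ need not be orientable when $M$ is.

The proof has two combinatorial steps. The first one gives the bound $O(V(\log V)^n)$. It borrows two tools from computational geometry, the range trees of Bentley \cite{bentley} and the fractional cascading of Chazelle and Guibas \cite{cg}. In the second step almost all the cells of this first filling are thrown away, leaving a large number of small holes. Only a few shapes of holes are possible, and two holes of the same shape may be joined by a tube, however far apart they are. Choosing pieces so small that they must repeat is a classical device in the design of algorithms \cite{adkf}. The pairing of isomorphic local pieces was used in topology by A. Gaifullin \cite{gaifullin}.

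The paper is organized as follows. In Section 1 we define fillings of cycles and give some elementary constructions. Section 2 describes how a cycle is drawn in a product of trees. The blocks are introduced in Section 3, which ends with the main result on cycles. In the last section we pass from cycles to manifolds.

\section{Cycles and fillings}

In this section we fix the notation and describe the operations from which all our fillings are made.

\subsection{Definition}

A {\em complex} is a finite regular CW complex. Its {\em size} $|X|$ is its number of cells, and its {\em degree} is the largest number of closed cells meeting a given closed cell.

All chains have coefficients modulo $2$. The {\em carrier} of a chain is the smallest subcomplex containing it. The size and the degree of a cycle are those of its carrier, and two cycles are {\em isomorphic} if their carriers are.

\begin{Definition}
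A {\em filling} of a cycle $z$ is a complex which contains the carrier of $z$ as a subcomplex and in which $z$ is a boundary.
\end{Definition}

In Sections 1 to 3 we start from a cycle of dimension $j$ and degree at most $D$. The word {\em bounded} and the notation $O(\cdot)$ refer to constants depending only on $j$ and $D$. All fillings are understood to have bounded degree.

\subsection{Elementary constructions}

\begin{Lemma}\label{sum}
Let $X$ have bounded degree, and let
$$z\ =\ \partial c+z_1+\cdots+z_r$$
be a relation between cycles of $X$, where each cell of $X$ lies in the carriers of a bounded number of the $z_i$. Suppose that the $z_i$ with $i\notin I$ can be grouped in isomorphic pairs, and that $z_i$ has a filling of size $S_i$ for $i\in I$. Then $z$ has a filling of size $O(|X|)+\sum_{i\in I}S_i$.
\end{Lemma}

\begin{proof}
Attach the given fillings to $X$ along the carriers. For each pair, with carriers isomorphic to $Z$, attach the product of $Z$ with a path of two edges, one end on each carrier. The sum of the two cycles bounds in this product. The carriers have total size $O(|X|)$, and each cell of $X$ takes part in a bounded number of attachments.
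\end{proof}

\begin{Lemma}\label{image}
Let $z$ be a cycle of a complex $X$ of bounded degree. Let $z'$ be obtained from $z$ in one of the following ways:
\begin{itemize}
\item by a map from $X$ to another complex which sends each closed cell isomorphically onto a closed cell, each cell having a bounded number of preimages;
\item by a subdivision of $X$ in which each cell is cut into a bounded number of cells, or by the inverse of such a subdivision.
\end{itemize}
If $z'$ has a filling of size $S$, then $z$ has a filling of size $S+O(|X|)$.
\end{Lemma}

\begin{proof}
In the first case $z+z'$ bounds in the mapping cylinder of the map onto its image. In the second case it bounds in a cylinder with one end subdivided. Apply Lemma \ref{sum}.
\end{proof}

\noindent
{\bf Remark.} The dimensions $0$ and $1$ are immediate. An even set of vertices is filled by a matching. A $1$-cycle is a sum of edge-disjoint polygons, and each of them bounds a disc cut in a zigzag. In both cases the size of the filling is linear. From now on $j\geq 2$.

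\subsection{Telescopes and caps}

Let $\Gamma$ be a subcomplex of a product of graphs $S_0\times S_1\times\cdots\times S_j$. For $m$ a power of $2$, we denote by $\Gamma^{(m)}$ the subdivision obtained by cutting each edge of $S_1,\ldots,S_j$ into $m$ edges. The factor $S_0$ is not subdivided.

The {\em telescope} from $\Gamma$ to $\Gamma^{(m)}$ is the space $\Gamma\times[0,\log_2m]$, with cells $\kappa\times\{s\}$ and $\kappa\times(s,s+1)$, where $\kappa$ is a cell of $\Gamma^{(2^s)}$. It has bounded degree if $\Gamma$ has. If each cell of $\Gamma$ extends in at most $j-1$ of the directions $1,\ldots,j$, summing a geometric series shows that its size is $O(|\Gamma|m^{j-1})$.

\begin{Definition}
The {\em cap} of side $m$ is the union of a cube $Q$ of dimension $j$ and of the telescope from $\partial Q$ to $(\partial Q)^{(m)}$.
\end{Definition}

A cap is a ball with the same boundary as $Q^{(m)}$, but its size is only $O(m^{j-1})$. For instance, when $j=2$ it has $4m-3$ faces, whereas $Q^{(m)}$ has $m^2$.

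\section{Cycles in a product of trees}

In this section we replace a given cycle by one which lies, apart from some caps, in the product of $j$ trees and an interval. A first bound for fillings will follow.

\subsection{Stretching a cycle}

By Lemma \ref{image} we may replace the cycle by its barycentric subdivision. Hence we consider a cycle $z$ made of $N$ simplices
$$\sigma=(a_0,a_1,\ldots,a_j),\qquad a_i\in A_i,$$
where the sets $A_i$ are disjoint, $|A_i|\leq N$, and each vertex belongs to at most $D$ simplices (after enlarging $D$). That $z$ is a cycle means:

\medskip
\noindent
$(*)$ \ {\it For each $i$, any choice of the $a_k$, $k\neq i$, is contained in an even number of simplices of $z$.}
\medskip

\noindent
In particular $N$ is even.

Let $S_i$ be the star with center $o$ and one edge $[o,a]$ for each $a\in A_i$. With $\sigma$ we associate the cube $\prod_i[o,a_i]$, with coordinates $t_i\in[0,1]$ vanishing at the centers. Let $\Gamma$ be the union of the faces $t_i=1$ of all these cubes, and let $\gamma$ be the sum of its $j$-cells. The vertices of $\Gamma$ correspond to the nonempty faces of the simplices of $z$, and the barycentric subdivision of $z$ is also a subdivision of $\gamma$. By Lemma \ref{image} it suffices to fill $\gamma$.

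The face $t_0=1$ of the cube of $\sigma$ is called {\em horizontal} and is denoted by $Q_\sigma$. The open cells on which $0<t_0<1$ are called {\em vertical}. We write
$$\gamma\ =\ \sum_\sigma Q_\sigma+\gamma_v .$$

Let $L\geq2$ be the smallest power of $2$ such that $2^L\geq N$, and let $\ell$ be a power of $2$ with $1\leq\ell\leq L$. In $\Gamma^{(L)}$, divide each $Q_\sigma$ into $(L/\ell)^j$ cubes of side $\ell$, and replace each of these by a cap. We obtain a complex $\Gamma'$ of bounded degree and size $O(NL^j/\ell)$. Let $\gamma'$ be the sum of its $j$-cells.

\begin{Lemma}\label{stretch}
If $\gamma'$ has a filling of size $S$, then $z$ has a filling of size $S+O(NL^j/\ell)$.
\end{Lemma}

\begin{proof}
Let $\Gamma_1$ be $\Gamma$ without the interiors of the $Q_\sigma$. The telescope from $\Gamma_1$ to $\Gamma_1^{(L)}$ has size $O(NL^{j-1})$. Attach $\Gamma$ to its first end and $\Gamma'$ to the other one, and put $J=[0,\log_2L]$. Since $\partial\gamma_v=\sum_\sigma\partial Q_\sigma$, we have
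$$\gamma\ =\ \partial(\gamma_v\times J)+\gamma'+\sum_\sigma\Lambda_\sigma,$$
where the sphere $\Lambda_\sigma$ consists of $Q_\sigma$, of $\partial Q_\sigma\times J$, and of the caps belonging to $\sigma$. These spheres are all isomorphic and their number is even. Lemma \ref{sum} gives a filling of $\gamma$, hence one of $z$.
\end{proof}

\subsection{Lists}

For $1\leq i\leq j$, let $T_i$ be a complete binary tree of depth $L$ having the elements of $A_i$ among its leaves. The set $A_0$ is treated differently: we identify it with $\{1,2,\ldots,H\}$.

For a simplex $\sigma$, let $R_\sigma$ be the product of the paths from the roots to $a_1,\ldots,a_j$, and let
$$B\ =\ \bigcup_\sigma R_\sigma\ \subset\ T_1\times\cdots\times T_j .$$
We denote by $B^+$ the subcomplex of $B$ on which at least one coordinate is a leaf. The {\em depth} of a vertex of $B$ is the vector $t\in\{0,\ldots,L\}^j$ of the depths of its coordinates. The {\em list} of a vertex $b$ is the set of the $a_0(\sigma)$ such that $b\in R_\sigma$.

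Each $R_\sigma$ has exactly one vertex of depth $t$. Hence there are at most $N$ vertices of depth $t$, and their lists have total length at most $N$.

We wish to cut the interval $[0,H]$ above $b$ at the elements of its list. However, two neighboring lists may be very different, and this would give cells with many faces. As in fractional cascading \cite{cg}, we therefore enlarge the lists.

\begin{Lemma}\label{lists}
There are sets $P_b\subset\{0,\ldots,H\}$, containing $0$, $H$ and the list of $b$, such that:
\begin{enumerate}
\item for each depth $t$, the sum of the $|P_b|$ over the vertices of depth $t$ is $O(N)$;
\item $|P_b|$ is bounded for $b\in B^+$;
\item if $b$ and $b'$ are at bounded distance, the number of elements of $P_{b'}$ between two consecutive elements of $P_b$ is bounded.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $d(b,b')$ be the sum of the distances in the $j$ trees. At most $(3j)^d$ vertices are at distance $d$ from a given one. Let $\nu_b$ be the counting measure on the list of $b$, and put
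$$\lambda=12j,\qquad \mu_b=\sum_{b'}\lambda^{-d(b,b')}\nu_{b'} .$$
We let $P_b$ consist of $0$, $H$, and the integers $x\in[1,H]$ such that
$$\lfloor\mu_b([0,x])\rfloor>\lfloor\mu_b([0,x-1])\rfloor .$$
Since $\mu_b\geq\nu_b$, this set contains the list of $b$. Moreover $|P_b|\leq2+\|\mu_b\|$, where $\|\mu_b\|$ is the total mass.

Two vertices of depths $t$ and $t'$ are at distance at least $\|t-t'\|_1$. So the sum of the $\|\mu_b\|$ at depth $t$ is at most
$$N\sum_{t'}\ \sum_{d\geq\|t-t'\|_1}(3j/\lambda)^d\ =\ O(N),$$
which proves 1.

Let $b\in B^+$. A vertex at distance $d$ from $b$ has a coordinate with at most $2^d$ leaves below it, hence its list has at most $2^dD$ elements. Thus $\|\mu_b\|\leq D\sum_d(6j/\lambda)^d=2D$, which proves 2.

Finally, an open interval between consecutive elements of $P_b$ has $\mu_b$-mass less than $1$. Its $\mu_{b'}$-mass is then less than $\lambda^{d(b,b')}$, and it contains at most $\lambda^{d(b,b')}+1$ elements of $P_{b'}$.
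\end{proof}

For a cell $\kappa$ of $B$, let $P_\kappa$ be the union of the $P_b$, where $b$ runs over the vertices of the closed cells containing $\kappa$. If $\kappa'$ is a face of $\kappa$, then $P_{\kappa'}\supset P_\kappa$.

\begin{Definition}
The complex $E$ is the space $B\times[0,H]$, with cells $\kappa\times\{x\}$ for $x\in P_\kappa$, and $\kappa\times(x,x')$ for consecutive elements $x,x'$ of $P_\kappa$.
\end{Definition}

By Lemma \ref{lists}, $E$ has bounded degree and size $O(NL^j)$, and the number of its cells above a cell of $B^+$ is bounded.

\subsection{A first filling}

Consider in $E$ the chain
$$c\ =\ \sum_\sigma R_\sigma\times[0,a_0(\sigma)].$$
We compute its boundary using $(*)$. The terms $R_\sigma\times\{0\}$ cancel, since they do not depend on $a_0$. The terms on which the $i$-th coordinate is the root cancel, since they do not depend on $a_i$. Denoting by $\partial^+R_\sigma$ the sum of the faces of $R_\sigma$ on which a coordinate is a leaf, we get
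\begin{equation}\label{bd}
\partial c\ =\ \sum_\sigma R_\sigma\times\{a_0(\sigma)\}+v,
\qquad v=\sum_\sigma\partial^+R_\sigma\times[0,a_0(\sigma)].
\end{equation}

We now attach $\Gamma'$ to $E$. For $i\geq1$, send each subdivided edge $[o,a]$ of $S_i$ onto the path from the root to $a$ in $T_i$. Send the center of $S_0$ to $0$ and each $a\in A_0$ to itself. This defines a map to $E$ on the subcomplex of $\Gamma'$ obtained by deleting the vertical cells and the interiors of the caps. Let $F$ be the result of gluing $\Gamma'$ to $E$ by this map.

Two cells with the same image belong to simplices having a common vertex, and each simplex contributes at most one preimage. Hence $F$ has bounded degree, and Lemma \ref{image} applies to the map $\Gamma'\to F$.

For each cap $C$ of a simplex $\sigma$, let $\overline C$ be the cube of side $\ell$ in $R_\sigma\times\{a_0(\sigma)\}$ having the same boundary. We call $a_0(\sigma)$ the {\em height} of $C$. By (\ref{bd}), the following chain of $F$ is a cycle:
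\begin{equation}\label{zeta}
\zeta\ =\ v+\sum_CC\ =\ \partial c+\sum_C(C+\overline C).
\end{equation}

\begin{Lemma}\label{reduce}
If $\zeta$ has a filling of size $S$, then $z$ has a filling of size $S+O(NL^j/\ell)$.
\end{Lemma}

\begin{proof}
The image of $\gamma'$ in $F$ is $\gamma_v^{(L)}+\sum_C C$, where $\gamma_v^{(L)}$ is the subdivision of $\gamma_v$. By Lemmas \ref{sum}, \ref{image} and \ref{stretch}, it suffices to make $\gamma_v^{(L)}+v$ a boundary with $O(NL^{j-1})$ new cells.

For $a\in A_0$, let $\Delta_a$ be a disc bounded by the edge $[o,a]$ and the interval $[0,a]$. For each vertical cell $\kappa\times(o,a)$, attach to $F$ the cell $\kappa\times\Delta_a$. The image of $\kappa$ lies in $B^+$, so this cell has a bounded number of faces and the degree remains bounded.

Write $\gamma_v^{(L)}=\sum_a y_a\times[o,a]$. By $(*)$, the chain $y_a\times\{a\}$ is the boundary of the sum of the subdivided $Q_\sigma$ with $a_0(\sigma)=a$. Hence $y_a$ is a cycle, and the boundary of $\sum_a y_a\times\Delta_a$ is $\gamma_v^{(L)}+v$.
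\end{proof}

\begin{propo}\label{crude}
A $j$-cycle of bounded degree and size $N$ has a filling of size $O(N(\log N)^j)$.
\end{propo}

\begin{proof}
Take $\ell=1$. Each sphere $C+\overline C$ has bounded size, and we fill it with one cell. By (\ref{zeta}), the cycle $\zeta$ bounds in the resulting complex, whose size is $O(NL^j)$. Apply Lemma \ref{reduce}.
\end{proof}

\section{Repeated blocks}

When $\ell$ is large, the cycle $\zeta$ is much smaller than the complex $E$. In this section we write it as a sum of small cycles using only a fraction $O(1/\ell)$ of the cells of $F$.

\subsection{Construction of the blocks}

The cells of dimension $j+1$ of $E$ will be called {\em top cells}. We distribute the top cells and the caps into blocks by the following algorithm.

\begin{itemize}
\item Cut each $T_i$ into complete subtrees of depth $\ell$, rooted at the vertices whose depth is a multiple of $\ell$. A {\em box} $\Theta$ is the union of the closed $j$-cells of $B$ lying in a given product of $j$ such subtrees. It has at most $K=2^{j(\ell+2)}$ cells.

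\item For each box, let $P_\Theta$ be the union of the $P_\kappa$ over its cells. Read $P_\Theta$ in increasing order and divide it into {\em groups} of $K\ell$ elements, the last one being possibly incomplete. The largest element of a complete group is called a {\em cut}.

\item A {\em block} is a box together with one of its groups. A top cell $\kappa\times(x,x')$ is assigned to the box containing $\kappa$ and to the group containing $x'$. A cap $C$ is assigned to the box above which $\overline C$ lies and to the group containing its height.
\end{itemize}

For a block $\beta$, let $c_\beta$ be the sum of the top cells of $c$ assigned to it, and put
$$\zeta_\beta\ =\ \partial c_\beta+\sum_{C\in\beta}(C+\overline C).$$
These are cycles, and their sum is $\zeta$ by (\ref{zeta}).

\begin{propo}\label{blocks}
The cycles $\zeta_\beta$ have the following properties:
\begin{enumerate}
\item each of them has size at most $2^{c_0\ell}$, where $c_0$ is bounded;
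\item each cell of $F$ lies in a bounded number of their carriers;
\item the union of their carriers has size $O(NL^j/\ell)$.
\end{enumerate}
\end{propo}

\begin{proof}
A block has at most $K^2\ell$ top cells. It has at most $DK\ell$ caps, since a height belongs to at most $D$ simplices and a simplex has at most one cap above a given box. This proves 1. Each cell of $F$ lies in a bounded number of closed top cells, caps $C$ and cubes $\overline C$, which proves 2.

To prove 3, we single out three families of cells.
\begin{itemize}
\item The cells of the caps. Their number is $O(NL^j/\ell)$.

\item The cells of $E$ above the {\em grid}, the part of $B$ on which some coordinate is a vertex whose depth is a multiple of $\ell$. The grid contains $B^+$, and its vertices have $O(L^j/\ell)$ different depths. By Lemma \ref{lists} there are $O(NL^j/\ell)$ such cells.

\item The faces of the {\em exceptional} top cells, those $\kappa\times(x,x')$ for which $[x,x']$ contains a cut of the box of $\kappa$. Each cut gives at most $2K$ of these top cells, and a box has at most $|P_\Theta|/(K\ell)$ cuts. Since $\sum_\Theta|P_\Theta|=O(|E|)$, this family also has $O(NL^j/\ell)$ cells.
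\end{itemize}

The three families are subcomplexes. So it suffices to show that a $j$-cell $e$ belonging to none of them occurs in no $\zeta_\beta$.

Since $e$ is not above the grid, the top cells having $e$ as a face all lie above the same box. Suppose that two of them, with intervals $(x_1,x_1')$ and $(x_2,x_2')$, belong to different groups. We may assume that there is a cut $p$ with $x_1'\leq p<x_2'$. The two closed intervals meet, hence $x_2\leq x_1'$, and the second top cell is exceptional. This contradicts the choice of $e$.

Thus all these top cells belong to one block $\beta_0$. If $e=\kappa\times\{a\}$ lies in a cube $\overline C$, then $C$ also belongs to $\beta_0$, because the top cell just below $e$ has upper endpoint $a$. Therefore $e$ occurs in no $\zeta_\beta$ with $\beta\neq\beta_0$. But $e$ does not occur in their sum $\zeta$, which is made of caps and of cells above $B^+$. Hence it does not occur in $\zeta_{\beta_0}$ either.
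\end{proof}

\subsection{Main result for cycles}

\begin{Theorem}\label{cycles}
For all $j\geq2$ and $D$ there are constants $C_1$ and $D_1$ such that every $j$-cycle modulo $2$ of degree at most $D$ and size at most $N$, where $N\geq16$, has a filling of degree at most $D_1$ and size at most
$$C_1\,\frac{N(\log N)^j}{\log\log N}.$$
\end{Theorem}

\begin{proof}
We use the notation of Section 2; the reduction made there multiplies the size by a bounded factor. By Proposition \ref{crude} we may suppose that $N$ is large. Let $\ell$ be the largest power of $2$ such that $m=2^{c_0\ell}$ satisfies
$$m^2\leq\tfrac12\log_2N .$$
Then $\ell\leq L$, and $\ell$ is at least a constant times $\log\log N$.

A regular CW complex is determined by its poset of cells \cite{bjorner}. Hence the $\zeta_\beta$ fall into at most $2^{m^2}\leq\sqrt N$ isomorphism classes. In each class we group the cycles in pairs, leaving out at most one. The cycles left out have bounded degree, and by Proposition \ref{crude} they have fillings of total size $O(\sqrt N\,m(\log m)^j)=O(N)$.

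We apply Lemma \ref{sum} to the relation $\zeta=\sum_\beta\zeta_\beta$, taking for $X$ the union of the carriers of the $\zeta_\beta$. By Proposition \ref{blocks} we obtain a filling of $\zeta$ of size $O(NL^j/\ell)$. Lemma \ref{reduce} completes the proof.
\end{proof}

\section{From cycles to manifolds}

In this section we apply the Pontryagin--Thom construction in a neighborhood of the complex given by Theorem \ref{cycles}. The scheme is that of \cite{cdmw}, with this neighborhood in place of a Euclidean ball. Constants now depend only on the dimension $n$.

\subsection{Definition}

\begin{Definition}
A closed Riemannian manifold has {\em bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. A compact manifold $W$ with boundary has bounded geometry if it has a collar isometric to $\partial W\times[0,1]$ and its double has bounded geometry.
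\end{Definition}

We will use two classical results.

\begin{itemize}
\item A metric of bounded geometry is bi-Lipschitz, with bounded constant, to a metric for which all covariant derivatives of the curvature are bounded and the injectivity radius is bounded below \cite{bmr,cgt}.

\item Let $M$ be a closed smooth manifold and $Y$ a finite complex. A map $\phi:M\to Y$ extends to some compact manifold bounded by $M$ if and only if $\phi_*(w\cap[M])=0$ in $H_*(Y;{\mathbb Z}/2)$ for every monomial $w$, including $1$, in the Stiefel--Whitney classes of $M$ \cite[Theorem 17.2]{cf}.
\end{itemize}

We also need the following principle, for which see Ferry and Weinberger \cite{fw}.

\begin{Lemma}\label{lip}
Let $T$ be a finite simply connected simplicial complex with $\pi_i(T)$ finite for $i\leq d$. Let $P$ be a cubical complex of dimension at most $d$, and let $f:P\to T$ be a continuous map which is $k_0$-Lipschitz on each cube of a subcomplex $P_0$. Then $f$ is homotopic, relative to $P_0$, to a map which is $k_1$-Lipschitz on each cube, where $k_1$ depends only on $T$, $d$ and $k_0$.
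\end{Lemma}

\begin{proof}
We proceed by induction on the skeleta. The maps $\partial[0,1]^i\to T$ with a given Lipschitz bound form a compact set. So each of them is joined, by a homotopy with bounded Lipschitz constant, to one of finitely many piecewise linear maps. Each of these has finitely many relative homotopy classes of extensions to $[0,1]^i$, and we fix a piecewise linear map in each class. Hence, on an $i$-cube outside $P_0$, we may replace $f$ by a map with bounded Lipschitz constant in the same class relative to the boundary. We extend this homotopy to $P$ and continue.
\end{proof}

\subsection{Main result for manifolds}

\begin{Theorem}\label{main}
Let $n\geq2$, and let $M$ be a closed Riemannian $n$-manifold of bounded geometry and volume at most $V$, where $V\geq16$. Suppose that $M$ is the boundary of a compact smooth manifold. Then $M$ is the boundary of a compact manifold $W$ of bounded geometry, not necessarily orientable, such that
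$${\rm vol}(W)\ \leq\ C_n\,\frac{V(\log V)^n}{\log\log V}.$$
The metric induced by $W$ on $M$ is $C_n$-bi-Lipschitz to the given one.
\end{Theorem}

\subsubsection{Proof of Theorem \ref{main}}

We smooth the metric as above, and we put $S=V(\log V)^n/\log\log V$.

\begin{enumerate}
\item There is a simplicial complex $Y$ of bounded degree and size $O(S)$, and a map $\phi:M\to Y$ which extends to a manifold $W_0$ bounded by $M$.

Choose a maximal $r$-separated set of points $p$, for a small constant $r$. Let $(\phi_p)$ be a partition of unity with bounded derivatives, subordinate to the balls $B(p,2r)$. It defines a map $\phi$ to the nerve $X$ of these balls, which has bounded degree and size $O(V)$.

Represent each class $\phi_*(w\cap[M])$ by a cycle of $X$. There is a bounded number of these cycles and their dimensions are at most $n$. Those of dimension $0$ have an even number of vertices, since the Stiefel--Whitney numbers of $M$ vanish. Attach to $X$ the fillings given by Theorem \ref{cycles} and by the Remark of Section 1. Triangulate the new cells by coning, in order of increasing dimension. In the resulting complex $Y$ all the classes vanish, which gives $W_0$.

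\item The complex $Y$ has a flat neighborhood made of $O(S)$ cubes.

Regard $Y$ as a subset of the Euclidean space having its vertices as an orthonormal basis. Color the vertices with a bounded number $q\geq3$ of colors, so that distinct vertices at graph distance at most $2$ have different colors. Sending each vertex to the basis vector of its color gives a linear map
$$\psi:Y\to\R^q\subset\R^q\times(\R^n)^q=\R^e .$$
Let $\delta=1/(\dim Y+1)$. If $|y-y'|<\delta$, the supports of $y$ and $y'$ meet, and therefore $|\psi(y)-\psi(y')|=|y-y'|$.

Put $\varepsilon=\delta/4$. Consider the pairs $(y,u)\in Y\times\R^e$ with $|u-\psi(y)|<\varepsilon$, and identify $(y,u)$ with $(y',u)$ when $|y-y'|<\delta$. In that case $|y-y'|<2\varepsilon$, so the relation is transitive. The quotient $U$ is a flat manifold with charts $u\mapsto[y,u]$. It is Hausdorff, since distinct points above the same $u$ lie in disjoint charts. The complex $Y$ is mapped into $U$ by $y\mapsto[y,\psi(y)]$.

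Lift to $U$ a cubical lattice of $\R^e$ whose mesh is a constant much smaller than $\varepsilon$. Let $U_0$ be the union of the closed cubes containing a point $[y,u]$ with $|u-\psi(y)|\leq\varepsilon/2$. Each simplex of $Y$ contributes a bounded number of cubes.

\item The manifold $M$ embeds in $U_0$ with a tubular neighborhood of radius bounded below.

Identify each $T_pM$ with $\R^n$. Let $\chi(x)\in(\R^n)^q$ be the sum of the vectors $\phi_p(x)\exp_p^{-1}(x)$, each placed in the factor given by the color of $p$. For a constant $\theta>0$ such that $|\theta\chi|\leq\varepsilon/4$, put
$$\iota(x)\ =\ [\,\phi(x),\ (\psi\phi(x),\theta\chi(x))\,].$$
This map has bounded derivatives and is homotopic to $\phi$ in the interior of $U_0$.

Given $x$, choose $p$ with $\phi_p(x)\geq\delta$. If $\iota(x')$ lies in a sufficiently small ball of constant radius around $\iota(x)$, then $\phi_p(x')\geq\delta/2$. In that case $\theta\exp_p^{-1}(x')$ is the quotient of the two components of $\iota(x')$ having the color of $p$. So $\iota$ has, on this ball, a left inverse with bounded derivatives. This proves the assertion.

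\item The Thom map of $M$ has a null-homotopy with bounded Lipschitz constant.

Put $k=e-n\geq n+5$. Let $G$ be the Grassmannian of unoriented $k$-planes in $\R^{e+2}$, and let $T$ be the Thom space of its tautological bundle, with a fixed piecewise smooth triangulation. The tubular neighborhood gives a map $g:U_0\to T$ with bounded Lipschitz constant, which sends the frontier of $U_0$ to the base point. Near $g^{-1}(G)=\iota(M)$, it has bounded derivatives and is uniformly transverse to $G$.

Since $e+1>2(n+1)$, general position gives an embedding of $W_0$ in ${\rm int}(U_0)\times[0,1)$ with boundary $\iota(M)\times\{0\}$. Hence $g$ is null-homotopic relative to the frontier.

In degrees less than $n+2$, the rational cohomology of the oriented Grassmannian is generated by Pontryagin classes, which are invariant under change of orientation. By the Thom isomorphism with twisted coefficients, the reduced rational homology of $T$ vanishes up to degree $e+1$. As $T$ is simply connected, Serre's theorem shows that $\pi_i(T)$ is finite for $i\leq e+1$.

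Lemma \ref{lip} now gives a map $f:U_0\times[0,2]\to T$ with bounded Lipschitz constant, such that $f(u,t)=g(u)$ for $t\leq1$, and $f(u,t)$ is the base point when $t=2$ or $u$ is on the frontier.

\item The map $f$ can be made smooth near $G$ and uniformly transverse to $G$, without changing it for $t\leq1/4$.

Embed the tautological bundle in a Euclidean space. Where $f$ is near $G$, we convolve it at a small constant scale and project it back to the bundle. We use a cutoff to leave it unchanged far from $G$ and for $t\leq1/2$. The new map has bounded derivatives on the preimage of a fixed neighborhood of $G$.

Say that $f$ is {\em $\eta$-transverse} at a point if its value is at distance at least $\eta$ from $G$, or if the fiber component of its differential has a right inverse of norm at most $1/\eta$. Cover the part $t\geq1/2$ of the preimage of a smaller neighborhood of $G$ by balls of small constant radius. Divide these into a bounded number of families, in each of which the doubled balls are disjoint.

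On a doubled ball, use a chart from a fixed finite trivializing atlas of the bundle. Subtract from the fiber coordinate of $f$ a small vector, multiplied by a cutoff equal to $1$ on the ball. By Sard's theorem an arbitrarily small vector gives transversality on the closed ball. The maps which occur form a precompact set in the $C^\infty$ topology. Hence for each $\eta>0$ there is an $\eta'>0$, depending only on $\eta$ and $n$, such that some vector of norm less than $\eta$ gives $\eta'$-transversality.

We treat the families one after the other, taking each time $\eta$ small enough to keep half of the transversality already obtained, including that for $t\leq1/2$. The number of families is bounded, so the final constant is bounded below.

\item The manifold $W=f^{-1}(G)$ has the required properties.

It is compact, its boundary is $\iota(M)\times\{0\}$, and it is a product for $t\leq1/4$. By the implicit function theorem, in a ball of constant radius around any of its points, it is the graph of a function with bounded derivatives. Hence its double has bounded curvature and injectivity radius bounded below. For the same reason each cube of $U_0\times[0,2]$ contains a bounded volume of $W$, so that ${\rm vol}(W)=O(S)$. By step 3 the metric induced on $M$ is bi-Lipschitz to the given one, with bounded constant. Multiplying the metric by a constant gives bounded geometry. \hfill $\Box$
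\end{enumerate}

\noindent
{\bf Remark.} The absence of orientations is used three times: the chain $c$ has bounded coefficients, any two isomorphic cycles can be joined by a tube, and the homotopy groups of $T$ are finite. We do not claim Theorem \ref{main} for oriented cobordism.

\end{document}
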